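\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{nota}[lem]{Notation}
\newtheorem{ex}[lem]{Example}
\newtheorem{rem}[lem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}

\title[Motivic zeta functions and the BCOV invariant]{Motivic zeta functions of Calabi--Yau degenerations and the asymptotics of the BCOV invariant}
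\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arbitrary algebraic one-parameter degeneration of Calabi--Yau manifolds, we show that the leading asymptotic coefficient of the BCOV invariant is determined by the motivic zeta function. This gives a formula for the coefficient in terms of Euler characteristics, valid on every simple normal crossing model and in every dimension. It extends the formula conjectured by Liu and Xia, which was known for Kulikov models. We deduce a pointwise locality theorem for the coefficient and a reciprocity law for the motivic zeta functions of a family over a complete curve.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $f:\X\to C$ be a morphism from a smooth projective complex variety onto a smooth projective curve, whose general fiber is a connected manifold of dimension $n$ with trivial canonical bundle. Fix a point $0\in C$ and a local coordinate $t$ at this point. Every smooth fiber $X_t$ has a BCOV invariant $\tau(X_t)>0$. It is built from the analytic torsions of the bundles $\Omega^p_{X_t}$, and is expected to be mirror to the generating series of genus one Gromov--Witten invariants, see \cite{BCOV}. It was constructed by Fang, Lu and Yoshikawa \cite{FLY} for $n=3$, and by Eriksson, Freixas i Montplet and Mourougane \cite{EFM} for all $n$. As $t$ tends to $0$, one has
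\begin{equation}\label{kappa}
 \log\tau(X_t)=\kappa\log|t|^2+o(\log|t|)
\end{equation}
with a rational number $\kappa$, see \cite{Yo2} for $n=3$ and \cite{EFM} in general. Since the curvature of $\log\tau$ is known, these numbers are the boundary conditions one needs in order to compute $\tau$ on a moduli space.

It is natural to ask for a formula for $\kappa$ which only involves the topology of the special fiber and the multiplicities of its components. For threefolds with a Kulikov model, i.e.~a semistable model with trivial relative canonical bundle, such a formula was conjectured by Liu and Xia \cite{LX}, on the basis of a global identity of Green, Griffiths and Kerr \cite{GGK}. It was proved for Kulikov models of any dimension in \cite{EFM}. For $n\geq3$, however, Kulikov models need not exist, even after base change. For an arbitrary normal crossing model, \cite{EFM} expresses $\kappa$ through Chern numbers of the strata and of the canonical divisor, and through the monodromy exponents on the graded pieces of the limit Hodge filtration. This expression is simplified there in several cases, for example for ordinary double points and in low dimension.

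In this paper we answer the question for all degenerations. Assume that the fiber over $0$ is a simple normal crossing divisor $\sum_{i\in I}N_iE_i$. Let $\omega$ be a volume form on the generic fiber, and let $\nu_i$ be its order along $E_i$ as a logarithmic relative form. For $J\subset I$, denote by $E_J^o$ the set of points which lie exactly on the components indexed by $J$.

\begin{thm*}[Theorem \ref{main}]
Put $w=\min_i\nu_i/N_i$. Then
\[
 12\,\kappa=\sum_{\{i,j\}\subset I}\frac{\gcd(N_i,N_j)^2}{N_iN_j}\,\chi(E^o_{\{i,j\}})-\sum_{i\in I}(\nu_i-wN_i)\,\chi(E_i^o),
\]
where the first sum runs over the subsets with two elements.
\end{thm*}

\noindent
So neither the Hodge filtration nor any Chern number other than an Euler characteristic is needed, and points on three or more components do not contribute.

\medskip
\noindent
The right hand side has an intrinsic meaning. Let $X$ be the variety over $\C(\!(t)\!)$ defined by $f$, and let $V(d)$ be the motivic integral of $\omega$ on the base change of $X$ to $\C(\!(t^{1/d})\!)$. The series $\sum_{d>0}V(d)T^d$ is the motivic zeta function of $(X,\omega)$, see \cite{NS} and \cite{HN}. Denote by $P_d(u)$ the virtual Poincar\'e polynomial of $V(d)$.

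\begin{thm*}[Corollary \ref{linear} and Theorem \ref{main}]
If $d$ is divisible by all $N_i$, then $P_d$ has degree $2n-2dw$, and
\[
 \kappa=\frac{1}{24\,d}\cdot\frac{\partial}{\partial u}\Big|_{u=1}u^{2dw-n}P_d(u).
\]
In particular, the motivic zeta function determines $\kappa$.
\end{thm*}

\noindent
A different link between motivic integration and $\tau$ was found by Zhang \cite{Zh} and Fu and Zhang \cite{FZ}, who used it for a fixed variety to prove that $\tau$ is a birational invariant. Here the motivic integrals are taken over the punctured disc, and what matters is their growth under ramified base change.

In Section \ref{sec drift} we extract from this growth a rational number, which we call the drift. By construction it does not depend on the model and is linear under base change, and this reduces both theorems to semistable models, which need not be minimal. For those we compute some characteristic numbers in Section \ref{sec char}, starting from the Chern class identity behind \cite{LW} and \cite{BCOV}. In Section \ref{sec asym} we combine them with Yoshikawa's theorem on singularities of Quillen metrics \cite{Yo1}. That theorem is also the analytic input of \cite{Yo2} and \cite{EFM}.

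\medskip
\noindent
Section \ref{sec appl} contains three applications. If the total space is smooth and its canonical bundle is trivial near the special fiber, then $\kappa$ is, up to a log canonical threshold, the Euler integral of a function which only depends on the germs of $f$. No assumption on the singularities of the fiber is needed. This is a pointwise version, in every dimension, of the locality theorem for threefolds in \cite{Yo2}. Next, $\kappa\neq0$ prevents the motivic zeta function from having just one simple pole. Finally, the drifts $\gamma_b$ at the points $b\in C$ satisfy the following identity, which extends the one of \cite{GGK} to all dimensions and to arbitrary singular fibers.

\begin{thm*}[Reciprocity law, Theorem \ref{reciprocity}]
Let $\deg\mathcal H^{p,q}$ be the stable degrees of the Hodge bundles of $f$. Then
\[
 \sum_{b\in C}\gamma_b=-12\sum_{p,q}(-1)^{p+q}\,p\,\deg\mathcal H^{p,q}.
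\]
\end{thm*}

\section{Preliminaries}

\subsection{Degenerations}\label{degenerations}
By a \emph{Calabi--Yau variety} we mean a smooth, projective, geometrically connected variety with trivial canonical bundle. A \emph{degeneration} is a morphism $f:\X\to C$ from a smooth connected projective complex variety onto a smooth projective curve, whose generic fiber is a Calabi--Yau variety of dimension $n\geq1$, together with a point $0\in C$. We call it \emph{snc} if $\X_0=f^{-1}(0)$ has simple normal crossings, and \emph{semistable} if moreover $\X_0$ is reduced. Every degeneration becomes snc after blowing up in $\X_0$. By \cite{KKMS}, it has a model all of whose fibers are semistable after a finite base change.

We fix a generator $\omega$ of the canonical bundle of the generic fiber, and a rational function $t$ on $C$ with a simple zero at $0$. Let $\Delta$ be a small disc around $0$, such that over $\Delta\setminus\{0\}$ the map $f$ is smooth and $\omega$ has neither zeros nor poles. We write $X_t$ for the fibers there, and $X$ for the base change of $\X$ to $K=\C(\!(t)\!)$. The topological Euler characteristic is denoted by $\chi$, and $\chi(X):=\chi(X_t)$.

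\begin{nota}\label{notation}
Let $f$ be snc with $\X_0=\sum_{i\in I}N_iE_i$. For $\emptyset\neq J\subset I$ put
\[
 E_J=\bigcap_{j\in J}E_j,\qquad E_J^o=E_J\setminus\bigcup_{i\notin J}E_i,\qquad m_J=\gcd\{N_j\mid j\in J\}.
\]
Let $\nu_i$ be the order along $E_i$ of $\omega$, viewed as a rational section of the logarithmic relative canonical bundle $K_{\X/C}(\X_{0,\mathrm{red}}-\X_0)$.
\end{nota}

\subsection{The motivic zeta function}
Let $\mathcal M$ be the Grothendieck ring of complex varieties, with the class $\LL$ of the affine line inverted. For $d>0$ let $X(d)$ be the base change of $X$ to $\C(\!(t^{1/d})\!)$. Choose a weak N\'eron model of $X(d)$, and put
\[
 V(d):=\sum_{W}[W]\,\LL^{-\ord_W\omega}\in\mathcal M,
\]
where $W$ runs over the components of its special fiber. By \cite{LS}, this class does not depend on the choice. The \emph{motivic zeta function} is $Z(T)=\sum_{d>0}V(d)T^d$. We use the normalization of \cite{HN}, which differs from that of \cite{NS} by a factor $\LL^n$.

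If $f$ is snc, then by \cite[Theorem 7.6]{NS} there are finite \'etale covers $\widetilde E_J^o\to E_J^o$ of degree $m_J$ such that
\begin{equation}\label{NS formula}
 V(d)=\sum_{\emptyset\neq J\subset I}(\LL-1)^{|J|-1}[\widetilde E_J^o]
 \sum_{\substack{k\in\Z_{>0}^J\\ \sum k_jN_j=d}}\LL^{-\sum k_j\nu_j}.
\end{equation}

\subsection{Quillen metrics and the BCOV invariant}\label{quillen}
Let $(W,g)$ be a compact K\"ahler manifold, and $(\xi,h)$ a Hermitian holomorphic vector bundle on $W$. The line
\[
 \lambda(\xi)=\bigotimes_q\det H^q(W,\xi)^{(-1)^q}
\]
carries the $L^2$-metric and the Quillen metric $\|\cdot\|_{Q,h}$. If $h'$ is a second metric on $\xi$, the anomaly formula of \cite{BGS} states that
\begin{equation}\label{anomaly}
 \log\frac{\|\cdot\|^2_{Q,h'}}{\|\cdot\|^2_{Q,h}}=\int_W\widetilde{\ch}(h,h')\Td(T_W,g).
\end{equation}
Here $\widetilde{\ch}$ is the Bott--Chern class, a form modulo the images of $\partial$ and $\bar\partial$. Its sign is fixed by the following formula for a line bundle with Chern forms $c$ and $c'$:
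\begin{equation}\label{BC line}
 \widetilde{\ch}(h,h')=\log(h'/h)\sum_{a,b\geq0}\frac{c^a\,c'^b}{(a+b+1)!}.
\end{equation}

\begin{defn}[\cite{FLY}, \cite{EFM}]\label{def tau}
Let $W$ be a Calabi--Yau variety of dimension $n$ with volume form $\omega$ and K\"ahler metric $g$. Let $\sigma$ be a nonzero element of $\bigotimes_p\lambda(\Omega^p_W)^{(-1)^pp}$, and give every $\Omega_W^p$ the metric induced by $g$. The \emph{BCOV invariant} is defined by
\[
 \log\tau(W)=\log\frac{\|\sigma\|_Q^2}{\|\sigma\|^2_{L^2}}
 -\frac1{12}\int_W\log|\omega|_g^2\;c_n(T_W,g)
 +\frac{\chi(W)}{12}\log\|\omega\|^2_{L^2}-\log B(W,g).
\]
\end{defn}

\noindent
The factor $B(W,g)$ makes $\tau(W)$ independent of $g$. Up to normalizing constants, it is a product of powers of the $L^2$-covolumes of the lattices $H^k(W,\Z)/(\text{torsion})$. These covolumes are determined by the cohomology ring and the K\"ahler class. Hence $B(X_t,g)$ is constant in $t$ if $g$ is the restriction of a K\"ahler metric on $\X$. This is all we use about $B$.

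\section{The drift of the motivic zeta function}\label{sec drift}

\noindent
In this section $f$ is an snc degeneration, and we keep Notation \ref{notation}.

\subsection{First moments}
Let $P:\mathcal M\to\Z[u,u^{-1}]$ be the virtual Poincar\'e polynomial. It is the ring morphism which sends a smooth projective variety to $\sum_k(-1)^kb_ku^k$, where the $b_k$ are its Betti numbers. We have $P(\LL)=u^2$, and $P(a)$ takes the value $\chi(a)$ at $u=1$. For a nonempty variety of dimension $r$, it has degree $2r$ and positive leading coefficient.

\begin{defn}
The \emph{first moment} of $a\in\mathcal M$ is
\[
 M(a):=\frac12\,\frac{\partial}{\partial u}\Big|_{u=1}u^{-n}P(a).
\]
\end{defn}

\begin{lem}\label{rules}
The map $M$ is additive. For $a\in\mathcal M$ and $k\in\Z$ we have
\[
 M(\LL^ka)=M(a)+k\chi(a),\qquad M((\LL-1)a)=\chi(a),\qquad M((\LL-1)^2a)=0.
\]
If $W$ is smooth and projective of pure dimension $r$, then $M([W])=\frac{r-n}{2}\chi(W)$.
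\end{lem}

\begin{proof}
The three rules follow from the Leibniz rule. By Poincar\'e duality, $u^{-r}P([W])$ is invariant under $u\mapsto u^{-1}$. So its derivative at $1$ vanishes, which gives the last claim.
\end{proof}

\subsection{Growth under ramification}

\begin{defn}
We put $w=w(X,\omega):=\min_{i}\nu_i/N_i$, and define the \emph{drift} by
\[
 \gamma=\gamma(X,\omega):=\sum_{J=\{i,j\}}\frac{m_J^2}{N_iN_j}\chi(E_J^o)-\sum_{i\in I}\nu_i\,\chi(E_i^o),
\]
where $J$ runs over the subsets of $I$ with two elements.
\end{defn}

\begin{prop}\label{growth}
There is a constant $c$ such that for all $d$ divisible by every $N_i$,
\[
 \deg P(V(d))=2n-2dw,\qquad \chi(V(d))=\chi(X),\qquad M(V(d))=\gamma d+c.
\]
If $f$ is semistable, then $c=0$.
\end{prop}

\begin{proof}
We apply $P$ to Equation (\ref{NS formula}). The term indexed by $J$ and $k$ is zero if $E_J^o$ is empty. Otherwise it has positive leading coefficient and degree $2n-2\sum k_j\nu_j$, which is at most $2n-2dw$. Equality holds for $J=\{i\}$ with $\nu_i=wN_i$. This proves the first formula. At $u=1$ only the terms with $|J|=1$ survive, so
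\begin{equation}\label{acampo}
 \chi(V(d))=\sum_iN_i\,\chi(E_i^o)=\chi(X),
\end{equation}
where the second equality is A'Campo's formula \cite{AC}.

Now we apply $M$ and use Lemma \ref{rules}. The terms with $|J|\geq3$ give zero. The term with $J=\{i\}$ is $[\widetilde E_i^o]\LL^{-d\nu_i/N_i}$, and gives
\[
 M([\widetilde E_i^o])-d\,\nu_i\,\chi(E_i^o).
\]
For $J=\{i,j\}$, every solution of $k_iN_i+k_jN_j=d$ gives $\chi(\widetilde E_J^o)=m_J\chi(E_J^o)$. The solutions correspond, via $k_iN_i$, to the multiples of $N_iN_j/m_J$ strictly between $0$ and $d$. There are $dm_J/(N_iN_j)-1$ of them. Adding up, we get $M(V(d))=\gamma d+c$ with
\[
 c=\sum_iM([\widetilde E_i^o])-\sum_{|J|=2}m_J\chi(E_J^o).
\]

Assume that $f$ is semistable. Then $\widetilde E_J^o=E_J^o$, and by inclusion and exclusion
\begin{equation}\label{incl excl}
 \sum_i[E_i^o]=\sum_J(-1)^{|J|-1}|J|\,[E_J],\qquad
 \sum_{|J|=2}[E_J^o]=\sum_J(-1)^{|J|}\binom{|J|}{2}[E_J].
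\end{equation}
As $E_J$ is smooth and projective of dimension $n+1-|J|$, Lemma \ref{rules} gives $M([E_J])=-\frac{|J|-1}{2}\chi(E_J)$. So the first moment of the first sum equals the Euler characteristic of the second one, i.e.~$c=0$.
\end{proof}

\begin{cor}\label{linear}
The numbers $w$ and $\gamma$ only depend on $Z(T)$. For every $e>0$,
\[
 w(X(e),\omega)=e\,w(X,\omega)\quad\text{and}\quad\gamma(X(e),\omega)=e\,\gamma(X,\omega).
\]
Moreover, $M(V(d))=\gamma d$ whenever $d$ is divisible by every $N_i$.
\end{cor}

\begin{proof}
By Proposition \ref{growth}, $w$ and $\gamma$ can be read off from the classes $V(d)$ with $d$ sufficiently divisible. The $d$-th coefficient of the zeta function of $X(e)$ is $V(ed)$. Hence passing from $X$ to $X(e)$ multiplies $w$ and $\gamma$ by $e$, and does not change $c$. Choosing $e$ such that $X(e)$ has a semistable model, we get $c=0$.
\end{proof}

\begin{rem}
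For $n=1$, the first sum in $\gamma$ is the number of nodes of a semistable reduction, divided by the degree of the base change. Sums with these weights are familiar for degenerations of curves, see for example \cite{EHN}.
\end{rem}

\section{Characteristic numbers of semistable degenerations}\label{sec char}

\noindent
In this section we assume that all singular fibers of $f$ are semistable. Let $T$ be the relative tangent bundle of $f$ which is logarithmic along all singular fibers. It is a vector bundle of rank $n$ on $\X$. We use the same letter for a divisor and its cohomology class, and write $\td(x)=x/(1-e^{-x})$.

\subsection{Two identities}
For a vector bundle $V$ of rank $n$ put
\[
 \Xi(V):=\sum_{p=0}^n(-1)^p\,p\,\ch\big({\textstyle\bigwedge^p}V^*\big).
\]
The first identity is classical, compare \cite{LW} and \cite{BCOV}.

\begin{lem}\label{LW}
Up to terms of degree greater than $n+1$,
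\[
 \Td(V)\,\Xi(V)=-c_{n-1}(V)+\frac n2c_n(V)-\frac1{12}c_1(V)c_n(V).
\]
\end{lem}

\begin{proof}
Let $x_1,\dots,x_n$ be the Chern roots of $V$. Then $\Xi(V)$ is the derivative of $\prod_i(1-ye^{-x_i})$ at $y=1$. Therefore
\[
 \Td(V)\,\Xi(V)=-\sum_i\frac{x_i}{e^{x_i}-1}\prod_{j\neq i}x_j
 =-\sum_i\Big(1-\frac{x_i}2+\frac{x_i^2}{12}+\dots\Big)\prod_{j\neq i}x_j.\qedhere
\]
\end{proof}

\begin{lem}\label{strata}
For every $J$ we have $\int_{E_J}c_{n+1-|J|}(T)=\chi(E_J^o)$. Moreover, the class $R:=\td(\X_0)^{-1}\prod_i\td(E_i)$ satisfies
\[
 \int_\X(R-1)\Td(T)\,\Xi(T)=-\frac1{12}\sum_{|J|=2}\chi(E_J^o).
\]
\end{lem}

\begin{proof}
Near $\X_0$, the bundle $T_\X(-\log\X_0)$ is an extension of a trivial line bundle by $T$. Its restriction to $E_J$ maps onto the logarithmic tangent bundle of the pair $(E_J,E_J\setminus E_J^o)$, with trivial kernel bundle. So the first claim is the logarithmic Gauss--Bonnet formula.

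We have $\log\td(x)=x/2-x^2/24+O(x^4)$, and $\X_0=\sum_iE_i$. Hence, up to terms of degree at least four,
\[
 R-1=\frac1{24}\Big(\X_0^2-\sum_iE_i^2\Big)=\frac1{12}\sum_{|J|=2}E_J.
\]
By Lemma \ref{LW}, the class $\Td(T)\,\Xi(T)$ starts with $-c_{n-1}(T)$. The second claim now follows from the first one.
\end{proof}

\subsection{The Gauss map}\label{gauss}
Let $q:Y\to\X$ be a birational morphism from a smooth projective variety, which is an isomorphism over the smooth locus of $f$, and such that the image $H$ of
\[
 q^*df:q^*T_\X\to q^*f^*T_C
\]
is a line bundle. Its kernel $U$ is a subbundle of $q^*T_\X$ of rank $n$. Let $Y_0=q^*\X_0$. Near $Y_0$ we have $H=q^*f^*T_C(-G)$ for an effective divisor $G$ supported in $Y_0$.

Now restrict $q^*df$ to $q^*T_\X(-\log\X_0)$. Its image $H'$ is a line bundle, which equals $H$ outside $Y_0$ and $q^*f^*T_C(-Y_0)$ near $Y_0$. Its kernel $U'$ is a vector bundle on $Y$, which equals $U$ outside $Y_0$ and $q^*T$ near $Y_0$.

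Finally, view $\omega$ as a rational section of $\det U^*$. Its divisor is contained in fibers, and we denote by $D$ the part which is supported in $Y_0$.

\begin{prop}\label{char number}
We have
\[
 12\int_Y\Td(U)\big(\Xi(U)-\td(-G)\,\Xi(U')\big)=\gamma+\int_Dc_n(U).
\]
\end{prop}

\begin{proof}
The quotient of $T_\X$ by $T_\X(-\log\X_0)$ is $\bigoplus_i\OO_{E_i}(E_i)$. Taking Todd classes and pulling back to $Y$, we get
\[
 \Td(U)\td(c_1(H))=\Td(U')\td(c_1(H'))\prod_i\td(q^*E_i).
\]
We have $c_1(H)=c_1(H')+Y_0-G$. The product of any two different summands is zero, because $H'$ and $\OO(Y_0)$ are trivial near $Y_0$. Thus
\[
 \td(c_1(H))=\td(c_1(H'))\td(Y_0)\td(-G),
\]
and so $\Td(U)\td(-G)=\Td(U')\,q^*R$.

The class $q^*R-1$ is a sum of multiples of divisors supported in $Y_0$, near which $U'=q^*T$. By Lemma \ref{LW} and Lemma \ref{strata}, the left hand side of the proposition is therefore equal to
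\[
 \int_Y\big(c_1(U')c_n(U')-c_1(U)c_n(U)\big)+\sum_{|J|=2}\chi(E_J^o).
\]
The divisors of $\omega$ in $\det U^*$ and in $\det U'^*$ are $D+D_1$ and $\sum_i\nu_i\,q^*E_i+D_1$, with the same divisor $D_1$ disjoint from $Y_0$. Since $U=U'$ near $D_1$, its two contributions cancel. By Lemma \ref{strata}, the last integral equals
\[
 \int_Dc_n(U)-\sum_i\nu_i\,\chi(E_i^o).
\]
As all $N_i$ are equal to $1$, this proves the claim.
\end{proof}

\section{The asymptotics of the BCOV invariant}\label{sec asym}

\noindent
We now determine the growth of every term in Definition \ref{def tau}. For a function $F$ on $\Delta\setminus\{0\}$, we write $F\sim a$ if $F(t)=a\log|t|^2+o(\log|t|)$.

\subsection{Fiber integrals}
In this subsection, $Y$ is any smooth connected projective variety of dimension $n+1$ with a surjective morphism to $C$. Estimates of the following kind are standard, see for example \cite{Yo1}. We include proofs of the weak forms we need.

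\begin{lem}\label{fiber integral}
Let $s$ be a rational section of a line bundle on $Y$ with a smooth Hermitian metric. Assume that over $\Delta$ its divisor $D$ is supported in $Y_0$. Then for every smooth $(n,n)$-form $\varphi$ on $Y$,
\[
 \int_{Y_t}\log\|s\|^2\,\varphi\;\sim\;\int_D\varphi.
\]
\end{lem}

\begin{proof}
Neither side changes if we blow up in $Y_0$. So we may assume that $Y_0=\sum_kM_kF_k$ has simple normal crossings. Let $s_k$ be the canonical section of $\OO(F_k)$, with a metric such that $\|s_k\|\leq1$. The volume of $Y_t$ is bounded, so by linearity it is enough to treat $s=s_k$.

From $\sum_kM_k\log\|s_k\|^2=\log|t|^2+O(1)$ we see that the functions
\[
 \rho_k=\log\|s_k\|^2/\log|t|^2
\]
are uniformly bounded on the fibers $Y_t$. Let $\Sigma$ be the singular locus of $Y_{0,\mathrm{red}}$. Outside $\Sigma$, the function $\rho_k$ extends continuously to $Y_0$, with value $1/M_k$ on $F_k$ and value $0$ on the other components.

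The currents of integration over $Y_t$ converge to that over $\sum_kM_kF_k$. In particular, the volume of $Y_t$ in a small neighborhood of $\Sigma$ is as small as we like once $t$ is close to $0$. Hence $\int_{Y_t}\rho_k\varphi$ tends to $\int_{F_k}\varphi$.
\end{proof}

\begin{lem}\label{bott chern}
Let $(\xi,h)$ and $(\xi',h')$ be vector bundles on $Y$ with smooth Hermitian metrics, identified outside $Y_0$ by an algebraic isomorphism. Let $\varphi$ be a sum of closed smooth forms of types $(p,p)$ on $Y$. Then
\[
 \int_{Y_t}\widetilde{\ch}(h,h')\,\varphi\;\sim\;\int_Y\big(\ch(\xi')-\ch(\xi)\big)\varphi.
\]
\end{lem}

\begin{proof}
For small $t\neq0$, neither side changes under a birational modification of $Y$. Choose a complete flag in the common generic fiber of $\xi$ and $\xi'$. After a modification, it extends to a flag of subbundles in each of them.

By the additivity of Bott--Chern classes, $\widetilde{\ch}(h,h')$ is the sum of the Bott--Chern classes of the graded pieces, up to the Bott--Chern classes of the two filtered Hermitian bundles. The latter are represented by smooth forms on $Y$, and contribute $O(1)$. So we may assume that $\xi$ is a line bundle and $\xi'=\xi(D)$, with $D$ supported in $Y_0$.

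In this case $h'/h=\|s_D\|^2$, where $s_D$ is the canonical rational section of $\OO(D)=\xi'\otimes\xi^{-1}$. By Equation (\ref{BC line}) and Lemma \ref{fiber integral}, the coefficient of $\log|t|^2$ is
\[
 \int_Y(c'-c)\sum_{a,b\geq0}\frac{c^a\,c'^b}{(a+b+1)!}\,\varphi=\int_Y(e^{c'}-e^c)\,\varphi.\qedhere
\]
\end{proof}

\subsection{The Quillen metric}
Assume again that all singular fibers of $f$ are semistable, and keep the notation of Section \ref{gauss}. Fix a K\"ahler metric $g$ on $\X$ with rational K\"ahler class. It induces a smooth metric on $U\subset q^*T_\X$, which extends the metrics on the tangent bundles of the $X_t$.

\begin{thm}[{\cite[Theorem 1.1]{Yo1}}]\label{yoshikawa}
Let $(\xi,h)$ be a Hermitian holomorphic vector bundle on $\X$, and let $\sigma$ be a generator of $\det Rf_*\xi$ near $0$. Then
\[
 \log\|\sigma(t)\|^2_{Q,h}=\Big(\int_G\Td(U)\,\frac{\Td(H)-1}{c_1(H)}\,q^*\ch(\xi)\Big)\log|t|^2+O(1).
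\]
\end{thm}

\noindent
Since $c_1(H)$ and $-G$ have the same restriction to the support of $G$, the coefficient can be rewritten as
\begin{equation}\label{yoshikawa2}
 \int_Y\Td(U)\big(1-\td(-G)\big)q^*\ch(\xi).
\end{equation}
We apply this to the bundles $\bigwedge^pT^*$ of logarithmic relative forms. Put
\[
 \lambda:=\bigotimes_p\big(\det Rf_*{\textstyle\bigwedge^p}T^*\big)^{(-1)^pp}.
\]

\begin{prop}\label{quillen growth}
Let $\sigma$ be a generator of $\lambda$ near $0$. For the metrics of Definition \ref{def tau} we have
\[
 \log\frac{\|\sigma(t)\|_Q^2}{\|\sigma(t)\|^2_{L^2}}\;\sim\;\frac1{12}\Big(\gamma+\int_Dc_n(U)\Big).
\]
\end{prop}

\begin{proof}
Choose a smooth Hermitian metric $h$ on $T$, and give the bundles $\bigwedge^pT^*$ the induced metrics. We have $q^*T=U'$ near $G$. So by Theorem \ref{yoshikawa} and Formula (\ref{yoshikawa2}),
\[
 \log\|\sigma\|^2_{Q,h}\;\sim\;\int_Y\Td(U)\big(1-\td(-G)\big)\Xi(U').
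\]
Extend $q^*h$ from a neighborhood of $Y_0$ to a smooth metric on $U'$. The metric on $\Omega^p_{X_t}$ used in Definition \ref{def tau} is the restriction of a smooth metric on $\bigwedge^pU^*$. The anomaly formula (\ref{anomaly}) and Lemma \ref{bott chern}, applied to $\xi=\bigwedge^pU'^*$ and $\xi'=\bigwedge^pU^*$, give
\[
 \log\frac{\|\sigma\|_Q^2}{\|\sigma\|^2_{Q,h}}\;\sim\;\int_Y\Td(U)\big(\Xi(U)-\Xi(U')\big).
\]
The sum of these two numbers was computed in Proposition \ref{char number}.

It remains to see that $\log\|\sigma\|^2_{L^2}\sim0$. The monodromy around $0$ is unipotent. By \cite{St}, the sheaves $R^kf_*\bigwedge^pT^*$ are locally free, and they are the graded pieces of the Hodge filtration on the canonical extension of the Gauss--Manin bundles. By the norm estimates of \cite{Sch}, the Hodge norm of a generator of the determinant of such a piece is bounded from above and from below by powers of $\big|\log|t|\big|$. Hence $\log\|\sigma\|^2_{L^2}=O(\log\big|\log|t|\big|)$.
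\end{proof}

\subsection{The formula for $\kappa$}

\begin{thm}\label{main}
Let $f:\X\to C$ be any degeneration of Calabi--Yau varieties. Then Equation (\ref{kappa}) holds with
\[
 12\,\kappa=\gamma(X,\omega)+\chi(X)\,w(X,\omega).
\]
In particular $\kappa$ is determined by the motivic zeta function. On every snc model,
\[
 12\,\kappa=\sum_{J=\{i,j\}}\frac{m_J^2}{N_iN_j}\chi(E_J^o)-\sum_{i\in I}(\nu_i-wN_i)\,\chi(E_i^o).
\]
\end{thm}

\begin{proof}
Consider a finite base change with ramification index $e$ at a point over $0$. Equation (\ref{kappa}) holds with coefficient $\kappa$ before the base change if and only if it holds with coefficient $e\kappa$ afterwards. By Corollary \ref{linear}, $\gamma$ and $w$ are multiplied by $e$ as well, and they do not depend on the model. So we may assume that all singular fibers are semistable.

We go through the four terms of Definition \ref{def tau}. The first one is given by Proposition \ref{quillen growth}, and the last one is constant. In the second one, $|\omega|_g$ is the norm of $\omega$ for a smooth metric on $\det U^*$, and $c_n(T_{X_t},g)$ is the restriction of a smooth Chern form of $U$. By Lemma \ref{fiber integral},
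\[
 -\frac1{12}\int_{X_t}\log|\omega|_g^2\;c_n(T_{X_t},g)\;\sim\;-\frac1{12}\int_Dc_n(U).
\]

For the third term, cover $\X_0$ by finitely many polydiscs on which $t=z_0\cdots z_r$ and, up to a bounded unit,
\[
 \omega=z_0^{\nu_0}\cdots z_r^{\nu_r}\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_r}{z_r}\wedge dz_{r+1}\wedge\dots\wedge dz_n.
\]
As $\nu_j\geq w$ for all $j$, each polydisc contributes $O(|t|^{2w}\big|\log|t|\big|^r)$ to $\|\omega\|^2_{L^2}$. A polydisc around a general point of a component with $\nu_i=w$ contributes at least a positive multiple of $|t|^{2w}$. Hence $\log\|\omega\|^2_{L^2}\sim w$.

In the sum of the four terms the integrals over $D$ cancel, and we obtain the first formula. By Proposition \ref{growth}, the zeta function determines $\gamma$, $w$ and $\chi(X)$. The second formula follows from the first one and Equation (\ref{acampo}).
\end{proof}

\begin{ex}
For a Kulikov model we may choose $\omega$ such that $N_i=1$ and $\nu_i=0$ for all $i$. Using Equation (\ref{incl excl}), we get
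\[
 \kappa=\frac1{12}\sum_{|J|=2}\chi(E_J^o)=\sum_J(-1)^{|J|}\frac{|J|(|J|-1)}{24}\chi(E_J).
\]
This is the formula of \cite{EFM} which proves the conjecture of Liu and Xia.
\end{ex}

\begin{ex}
The minimal snc model of a cuspidal cubic curve has three rational tails with $N_i=1,2,3$ and $\nu_i=0$. They are attached to a rational curve with $N_i=6$ and $\nu_i=-1$. So $\gamma=\frac16+\frac13+\frac12-1=0$, and $\kappa=0$, as it must be for a curve with potentially good reduction.
\end{ex}

\section{Applications}\label{sec appl}

\subsection{Locality}
Let $f:\Y\to C$ be a degeneration such that $\omega$ generates $K_{\Y/C}$ near $\Y_0$. We make no assumption on the singularities of $\Y_0$. For $y\in\Y_0$, let $\mathcal A_{d,y}$ be the variety of jets
\[
 \psi:\operatorname{Spec}\C[s]/(s^{d+1})\to\Y
\]
centered at $y$ with $\psi^*t=s^d$. It only depends on the germ of the function $t$ at $y$.

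\begin{cor}\label{locality}
The limit $\gamma_y:=\lim_{d}M([\mathcal A_{d,y}]\LL^{-nd})/d$, taken along the factorials, exists. It is a constructible function of $y$ which vanishes at the smooth points of $f$, and
\[
 12\,\kappa=\int_{\Y_0}\gamma_y\,d\chi+\big(\lct(\Y,\Y_0)-1\big)\chi(X).
\]
\end{cor}

\begin{proof}
Let $h:\X\to\Y$ be a log resolution of $\Y_0$, and let $a_i$ be the log discrepancy of $E_i$ over $\Y$. Then $\nu_i=a_i-N_i$, so $w=\lct(\Y,\Y_0)-1$.

By \cite[Theorem 3.3.1]{DL}, the class $[\mathcal A_{d,y}]\LL^{-nd}$ is given by Equation (\ref{NS formula}), with every $\widetilde E_J^o$ replaced by its fiber over $y$. The computation of the first moment in Proposition \ref{growth} applies without change, and shows that
\[
 \gamma_y=\sum_{J=\{i,j\}}\frac{m_J^2}{N_iN_j}\chi\big(E_J^o\cap h^{-1}(y)\big)-\sum_i\nu_i\,\chi\big(E_i^o\cap h^{-1}(y)\big).
\]
This function is constructible, and its Euler integral is $\gamma$. At a smooth point of $f$ we have $[\mathcal A_{d,y}]=\LL^{nd}$, so $\gamma_y=0$. Now apply Theorem \ref{main}.
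\end{proof}

\begin{ex}
Assume that the critical locus of $f$ in $\Y_0$ is a disjoint union of manifolds $S$, and that transversally to $S$ the function $t$ is a nondegenerate quadratic form in $r_S\geq2$ variables. Then the log canonical threshold is $1$. Blowing up $S$ gives a component with $N_i=2$ and $\nu_i=r_S-2$. Its fibers over $S$ are projective spaces of dimension $r_S-1$, which meet the rest of the special fiber in a smooth quadric. Hence
\[
 24\,\kappa=\sum_{r_S\text{ even}}r_S\,\chi(S)-\sum_{r_S\text{ odd}}(r_S-3)\,\chi(S).
\]
For an ordinary double point we recover the values of \cite{EFM}, namely $(n+1)/24$ for odd $n$ and $-(n-2)/24$ for even $n$.
\end{ex}

\subsection{Poles of the motivic zeta function}
By \cite{HN}, the largest pole of the motivic zeta function is governed by $w$. Theorem \ref{main} shows that analytic torsion sees more of its polar part.

\begin{cor}
If $(1-\LL^aT^b)Z(T)$ is a polynomial for some $a\in\Z$ and $b>0$, then $\kappa=0$.
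\end{cor}

\begin{proof}
The assumption gives $V(d+e)=\LL^{ae/b}V(d)$ for large $d$ and all positive multiples $e$ of $b$. Take $d$ and $e$ divisible by every $N_i$, and use Proposition \ref{growth}. Comparing degrees, we get $w=-a/b$. Comparing first moments by means of Lemma \ref{rules}, we get $\gamma=\chi(X)\,a/b$. So $\kappa=0$ by Theorem \ref{main}.
\end{proof}

\begin{rem}
If $\kappa\neq0$, the argument does not locate the remaining poles. In particular it does not decide the question of Halle and Nicaise \cite{HN} whether all poles give eigenvalues of the monodromy.
\end{rem}

\subsection{A reciprocity law}
Let $f:\X\to C$ be as in Section \ref{degenerations}, with arbitrary singular fibers. Denote by $\gamma_b$ the drift of $\omega$ at $b\in C$. If the fiber over $b$ is smooth, then $\gamma_b=-\chi(X)\ord_b\omega$, so almost all $\gamma_b$ vanish.

Choose a finite cover $C'\to C$ over which $f$ has a model $f'$ with semistable fibers. The \emph{stable degree} $\deg\mathcal H^{p,q}$ is the degree of the $q$-th direct image under $f'$ of the sheaf of logarithmic relative $p$-forms, divided by the degree of the cover.

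\begin{thm}[Reciprocity law]\label{reciprocity}
We have
\[
 \sum_{b\in C}\gamma_b=-12\sum_{p,q}(-1)^{p+q}\,p\,\deg\mathcal H^{p,q}.
\]
\end{thm}

\begin{proof}
By Corollary \ref{linear}, the left hand side is multiplied by the degree under a finite base change. So we may assume that all singular fibers are semistable. Then the right hand side is $-12\deg\lambda$.

For every singular fiber $\X_b$, let $R_b$ be the class defined in Lemma \ref{strata}. Comparing $T_\X$ and $T_C$ with their logarithmic versions, we find
\[
 \Td(T_\X)\,f^*\Td(T_C)^{-1}=\Td(T)\prod_bR_b=\Td(T)\Big(1+\sum_b(R_b-1)\Big),
\]
because different fibers are disjoint. By the Grothendieck--Riemann--Roch theorem, Lemma \ref{LW} and Lemma \ref{strata},
\[
 -12\deg\lambda=\int_\X c_1(T)c_n(T)+\sum_b\sum_{|J|=2}\chi(E_{b,J}^o),
\]
where the additional index indicates the fiber. The divisor of $\omega$ gives
\[
 c_1(T)=-\sum_{b\in C}\sum_i\nu_{b,i}E_{b,i}.
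\]
So the integral equals $-\sum_{b,i}\nu_{b,i}\,\chi(E^o_{b,i})$ by Lemma \ref{strata}, and the total is $\sum_b\gamma_b$.
\end{proof}

\end{document}
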